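# The sharp Moser–Trudinger–Onofri inequality under moment constraints of order two, three and five

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chang and Hang showed that if the moments of $e^{2u}$ on $\mathbb S^2$ vanish up to order $m$, then Onofri's inequality holds with coefficient $1/N_m+\varepsilon$ and an additive constant. They asked for the best constant when $m\ge2$. For $m=2,3,5$ we prove the inequality with the optimal coefficients $\frac14,\frac16,\frac1{12}$ and additive constant zero. Equality holds only for constant functions. For every $m$ we also prove an inequality with additive constant zero and an explicit coefficient of the optimal order $m^{-2}$.

## 1. Introduction

Integrals and norms on $\mathbb S^2$ refer to the rotation invariant **probability** measure. Let $g_l$ denote the component of $g$ in the spherical harmonics of degree $l$, and put $\lambda_l=l(l+1)$. Call $g$ **$m$-balanced** if $g_1=\dots=g_m=0$. Equivalently, $\int pg=0$ for every polynomial $p$ of degree at most $m$ with $\int p=0$. For $u\in H^1(\mathbb S^2)$ put
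$$L(u)=\log\int e^{2u}-2\int u .$$
Let $N_m$ be the least number of nodes of a cubature formula of degree $m$ on $\mathbb S^2$ with nonnegative weights. One has $N_1=2$, $N_2=4$, $N_3=6$ and $N_5=12$, attained by an antipodal pair, the tetrahedron, the octahedron and the icosahedron (see [DGS]).

### Known results

Onofri [O] proved $L(u)\le\int|\nabla u|^2$. When $e^{2u}$ is $m$-balanced, the following improvements are known.

- For $m=1$, Aubin [A] obtained the coefficient $\frac12+\varepsilon$ with an additive constant. Gui and Moradifam [GM] proved the sharp form $L(u)\le\frac12\int|\nabla u|^2$.
- For every $m$, Chang and Hang [CH] proved
$$L(u)\le\Big(\frac1{N_m}+\varepsilon\Big)\int|\nabla u|^2+c_\varepsilon .$$
They showed that no coefficient below $1/N_m$ is possible, whatever the additive constant [CH, Lemma 3.1]. They asked for the best additive constant when $m\ge2$. For $m=2$ they obtained the constant zero with an unspecified coefficient below $\frac12$.
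- Zhou and Zou [ZZ, Theorem 1.4] removed the $\varepsilon$. They proved $L(u)\le N_m^{-1}\int|\nabla u|^2+C_m$ for some finite $C_m$.

Sharp analogues are known on the circle [W], on $\mathbb S^n$ for first moments [GLWY], and on the CR sphere for holomorphic moments [LS]. To our knowledge, the best $C_m$ on $\mathbb S^2$ was not known for any $m\ge2$.

### New results

**Theorem 1.** *Let $m\in\{2,3,5\}$, so that $N_m=4,6,12$ respectively. If $u\in H^1(\mathbb S^2)$ and $e^{2u}$ is $m$-balanced, then*
$$\log\int e^{2u}-2\int u\ \le\ \frac1{N_m}\sum_{l>m}\lambda_l\|u_l\|_2^2\ \le\ \frac1{N_m}\int|\nabla u|^2 .$$
*The first inequality is strict unless $u$ is constant.*

Both the coefficient and the additive constant zero are optimal. For example, let $\mu$ be the standard area measure, as in [CH]. For $m=2$ and $\int u\,d\mu=0$, the theorem gives
$$\log\Big(\frac1{4\pi}\int e^{2u}d\mu\Big)\le\frac1{16\pi}\int|\nabla u|^2d\mu .$$

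Theorem 1 follows from a constrained form of the logarithmic Hardy–Littlewood–Sobolev inequality [B, CL]. For a probability density $f$ put
$$S(f)=\int f\log f,\qquad E(f)=\sum_{l\ge1}\frac{\|f_l\|_2^2}{\lambda_l}.$$

**Theorem 2.** *Let $m\in\{2,3,5\}$. Every $m$-balanced probability density with $S(f)<\infty$ satisfies*
$$S(f)\ge N_m E(f),$$
*with equality only for $f=1$. The constant $N_m$ is optimal.*

The analogue for $m=1$ is proved in [GKSV], where it is also credited to Andreasson, Berman and Svensson. For $m\geq2$, [GKSV] proves $S\ge DE-C$ for each $D<(\lfloor m/2\rfloor+1)^2$, with an unspecified $C$.

We do not determine the best $C_m$ for $m=4$ or $m\ge6$. For general $m$ we prove the following.

**Theorem 3.** *Let $m\ge1$ and $D_m=\lfloor (m+2)^2/4\rfloor$. If $u\in H^1(\mathbb S^2)$ and $e^{2u}$ is $m$-balanced, then*
$$L(u)\le\frac{2}{D_m}\int|\nabla u|^2 .$$

The Gauss product rule gives $N_m\le(m+1)(\lfloor m/2\rfloor+1)\le 2D_m$. So this coefficient is within a factor $4$ of the best possible one, uniformly in $m$.

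### Method

We construct an analytic family of $L^2$ contractions and evaluate their bilinear forms on $f^{(1+\zeta)/2}$. The derivative at $\zeta=1$ is $S-N_mE$. A contour integral expresses this derivative as a sum of two nonnegative terms.

Analytic families go back to Stein [St], and differentiating at an endpoint to obtain entropy goes back to Hirschman [Hi]. Our family is a modification of the conformal intertwining operators used by Beckner [B]. It also involves the extremal polynomials of Delsarte, Goethals and Seidel [DGS].

## 2. Preliminaries

**From entropy to Onofri.** Suppose $S\ge DE$ holds for all $m$-balanced densities of finite entropy. Let $u\in H^1$ with $e^{2u}$ $m$-balanced, and put $f=e^{2u}/\int e^{2u}$. Then $f\in L^2$ by Onofri's inequality, and
$$S(f)+L(u)=2\int(f-1)u=2\sum_{l>m}\int f_lu_l\le DE(f)+\frac1D\sum_{l>m}\lambda_l\|u_l\|_2^2 .\tag{1}$$
Hence Theorem 2 implies Theorem 1, including the equality case. The optimality in Theorem 2 follows from (1) and [CH, Lemma 3.1].

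**Smoothing.** If $f$ is an $m$-balanced density, then $f^\delta=e^{\delta\Delta}f$ is a smooth, positive, $m$-balanced density. Jensen's inequality gives $S(f^\delta)\le S(f)$. As $\delta\downarrow0$, we have $E(f^\delta)\uparrow E(f)$ and $f^\delta\to f$ in $L^1$.

**Zonal kernels.** For $x,y\in\mathbb S^2$ put $s=s(x,y)=(1-x\cdot y)/2$. For fixed $x$, this is uniformly distributed on $[0,1]$. Let
$$p_l(s)=P_l(1-2s)=\sum_{i=0}^l c_{li}s^i,\qquad c_{l0}=1,\quad c_{l1}=-\lambda_l,$$
be the shifted Legendre polynomials. By the Funk–Hecke formula, a kernel $K(s(x,y))$ acts on harmonics of degree $l$ as multiplication by $\widehat K(l)=\int_0^1Kp_l\,ds$.

We use the classical formula
$$\int_0^1s^{z-1}p_l(s)\,ds=\sum_{i=0}^l\frac{c_{li}}{z+i}=\frac1z\prod_{j=1}^l\frac{j-z}{j+z}\qquad(\operatorname{Re}z>0).\tag{2}$$
It holds because the middle expression vanishes at $z=1,\dots,l$ by orthogonality and has residue $1$ at $z=0$.

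## 3. A contour integral criterion

Let $0<\theta<1$, and let $k(s,t)$ be a bounded real measurable function on $(0,1)\times[\theta,\infty)$. For $\operatorname{Re}\zeta>1$ define
$$T_\zeta(s)=\zeta(\zeta-1)\int_\theta^\infty k(s,t)\Big(\frac\theta t\Big)^{\zeta}dt,\qquad \tau_l(\zeta)=\widehat{T_\zeta}(l).$$
Also put $H(s,t)=\int_\theta^tk(s,t')\,dt'$.

**Proposition 4.** *Let $D>0$ and assume the following.*

1. *Each $\tau_l$ extends holomorphically to $\operatorname{Re}\zeta>-1$, and $|\tau_l|\le1$ on $\operatorname{Re}\zeta\ge0$.*
2. *$\tau_0\equiv1$. For $l>m$, $\tau_l(1)=0$ and $\tau_l'(1)=-D/\lambda_l$.*
3. *$H\ge0$ everywhere, and $H(s,t)>0$ for $\theta<t\le1$.*

*Then $S(f)\ge DE(f)$ for every $m$-balanced density of finite entropy, with equality only for $f=1$.*

**Proof.** First let $f$ be smooth and positive. Put $g^\zeta=f^{(1+\zeta)/2}$, an entire $L^2$-valued function of $\zeta$. For $\operatorname{Re}\zeta\ge0$ define
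$$\Phi(\zeta)=\sum_{l\ge0}\tau_l(\zeta)\int\big((g^\zeta)_l\big)^2 ,$$
with no complex conjugation. By condition 1, the series converges uniformly on compact sets. Thus $\Phi$ is continuous on the closed half-plane and holomorphic in its interior, and
$$|\Phi(\zeta)|\le\int f^{1+\operatorname{Re}\zeta}.\tag{3}$$

At $\zeta=1$, the term $l=0$ has value $1$ and derivative $S(f)$. The terms $1\le l\le m$ vanish to second order, since $f$ is $m$-balanced. Condition 2 therefore gives
$$\Phi(1)=1,\qquad\Phi'(1)=S(f)-DE(f).$$

We evaluate
$$\mathcal R(f)=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=2}\frac{4\Phi(\zeta)}{(\zeta^2-1)^2}\,d\zeta$$
in two ways.

First move the contour to the imaginary axis, which (3) permits. The residue at $1$ is $\Phi'(1)-\Phi(1)$. On the imaginary axis $|\Phi|\le1$, and $\frac2\pi\int_{\mathbb R}(1+\eta^2)^{-2}d\eta=1$. Hence
$$\mathcal R(f)=S(f)-DE(f)-1+\frac2\pi\int_{\mathbb R}\frac{\operatorname{Re}\Phi(i\eta)}{(1+\eta^2)^2}\,d\eta\ \le\ S(f)-DE(f).\tag{4}$$

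Second, on $\operatorname{Re}\zeta=2$ the Funk–Hecke formula gives
$$\Phi(\zeta)=\iint T_\zeta(s)\,r^{1+\zeta},\qquad r=\sqrt{f(x)f(y)}.$$
By residues,
$$W(X):=\frac1{2\pi i}\int_{\operatorname{Re}\zeta=2}\frac{4\zeta X^\zeta\,d\zeta}{(\zeta-1)(\zeta+1)^2}=\begin{cases}0,&0<X\le1,\\[2pt] X+\dfrac{2\log X-1}{X},&X\ge1.\end{cases}$$
This function is continuous, and $W'(X)=1+(3-2\log X)X^{-2}>0$ for $X>1$. All the integrals converge absolutely. Fubini's theorem and an integration by parts in $t$ give
$$\mathcal R(f)=\iint r\,\mathcal E(s,r),\tag{5}$$
where
$$\mathcal E(s,r)=\int_\theta^\infty k(s,t)\,W\Big(\frac{\theta r}t\Big)dt=\int_\theta^\infty H(s,t)\,W'\Big(\frac{\theta r}t\Big)\frac{\theta r}{t^2}\,dt .$$
The function $\mathcal E$ is continuous in $r$ and vanishes for $r\le1$. By condition 3, it is strictly positive for $r>1$. Combining (4) and (5),
$$S(f)\ge DE(f)+\iint r\,\mathcal E(s,r)\ge DE(f).$$

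Smoothing and Fatou's lemma extend both inequalities to all $m$-balanced densities of finite entropy. If $S(f)=DE(f)$, then $f(x)f(y)\le1$ almost everywhere. Integrating in $y$ gives $f\le1$, so $f=1$. ∎

## 4. The kernels and their multipliers

Let $m\in\{2,3,5\}$. Put $D=N_m$, $n=m+1$ and $\theta=2D/\lambda_n$. Define
$$\Psi(Z)=\frac1Z\int_0^Zp_n(s)\,ds\quad(0<Z\le1),\qquad\Psi(Z)=0\quad(Z\ge1).$$
This function is continuous. On $[0,1]$ it equals
$$\begin{aligned}
&1-6Z+10Z^2-5Z^3&&(m=2),\\
&1-10Z+30Z^2-35Z^3+14Z^4&&(m=3),\\
&1-21Z+140Z^2-420Z^3+630Z^4-462Z^5+132Z^6&&(m=5).
\end{aligned}$$
Choose polynomials $a,b$ of degree at most $m$ as follows, and put $d=a+b+\Psi'$ on $(0,1)$.

| $m$ | $\theta$ | $\chi(s)$ | $a(s)$ | $b(s)$ | $d(s)/s$ |
|---|---|---|---|---|---|
| 2 | $\frac23$ | $1-\frac32s$ | $6\chi^2$ | $s\chi$ | $3-3s$ |
| 3 | $\frac35$ | $1-2s$ | $10(1-s)\chi^2$ | $0$ | $10-25s+16s^2$ |
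| 5 | $\frac47$ | $1-5s+5s^2$ | $21(1-s)\chi^2$ | $-s(1-s)(9-10s)\chi$ | $40-251s+585s^2-590s^3+217s^4$ |

The zeros of $a$ are the values of $s$ between distinct vertices of the corresponding polyhedron. Define
$$k(s,t)=\begin{cases}\dfrac{1-\theta/t}{1-\theta}\,d(s),&\theta\le t\le1,\\[8pt] a(s)+\dfrac{b(s)}{t^2}+\Psi'(ts),&t>1.\end{cases}\tag{6}$$
We verify conditions 1 and 2 in this section, and condition 3 in Section 5.

For $z\ge0$ let $\nu(z)=\int_0^1\Psi'(Z)Z^zdZ$. Since $Z\Psi'=p_n-\Psi$, integration by parts gives $\nu(z)=\int_0^1p_nZ^{z-1}dZ+\nu(z)/z$ for $z>0$. By (2) and continuity,
$$\nu(z)=-\frac1{1+z}\prod_{j=2}^n\frac{j-z}{j+z}.$$
We use this formula to extend $\nu$ to a rational function. In particular $\nu(0)=-1$, $\nu(1)=-1/\lambda_n$, and $\nu(2)=\dots=\nu(n)=0$. For $t\ge1$,
$$\int_0^1\Psi'(ts)p_l(s)\,ds=\sum_{i=0}^lc_{li}\,\nu(i)\,t^{-i-1}.\tag{7}$$

### Degrees $l>m$

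The polynomials $a,b,d$ are orthogonal to $p_l$. So (7) gives
$$\tau_l(\zeta)=\zeta(\zeta-1)\theta^\zeta\sum_i\frac{c_{li}\nu(i)}{\zeta+i}.$$
By (2),
$$\nu(-\zeta)\sum_i\frac{c_{li}}{\zeta+i}=-\frac1{\zeta(1+\zeta)}\prod_{j=n+1}^l\frac{j-\zeta}{j+\zeta}.$$
This rational function vanishes at infinity. Its poles are simple and lie among $0,-1,\dots,-l$, and its residue at $-i$ is $c_{li}\nu(i)$. It therefore equals $\sum_ic_{li}\nu(i)/(\zeta+i)$. Consequently
$$\tau_l(\zeta)=\theta^\zeta\,\frac{1-\zeta}{1+\zeta}\prod_{j=n+1}^l\frac{j-\zeta}{j+\zeta}.$$
Every factor has modulus at most $1$ on $\operatorname{Re}\zeta\ge0$. Moreover $\tau_l(1)=0$, and
$$\tau_l'(1)=-\frac\theta2\prod_{j=n+1}^l\frac{j-1}{j+1}=-\frac{\theta\lambda_n}{2\lambda_l}=-\frac D{\lambda_l}.$$

### Degrees $l\le m$

Put
$$\alpha_l=\frac{\theta}{1-\theta}\,\widehat d(l),\qquad\gamma_l=\frac{\lambda_l}{\lambda_n}+\widehat b(l),\qquad\beta_l=1-\alpha_l-\gamma_l .$$
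Then
$$\int_0^1k(s,t)p_l(s)\,ds=\alpha_l\Big(\frac1\theta-\frac1t\Big)+\mathbf 1_{t>1}\Big[\beta_l\Big(1-\frac1t\Big)-\gamma_l\Big(\frac1t-\frac1{t^2}\Big)\Big].$$
For $t\le1$ this is the definition of $\alpha_l$. For $t>1$, both sides have the form $\text{const}-1/t+\gamma_l/t^2$ by (7), and they agree as $t\downarrow1$. Integrating in $t$ gives
$$\tau_l(\zeta)=\alpha_l+\beta_l\,\theta^\zeta+\gamma_l\,\theta^\zeta\,\frac{1-\zeta}{1+\zeta}.\tag{8}$$

In all three cases $(\alpha_0,\beta_0,\gamma_0)=(1,0,0)$, so $\tau_0\equiv1$. The remaining coefficients, computed from (2), are:

| $(m,l)$ | $\alpha_l$ | $\beta_l$ | $\gamma_l$ |
|---|---|---|---|
| (2,1) | 0 | 3/4 | 1/4 |
| (2,2) | −1/5 | 3/4 | 9/20 |
| (3,1) | 3/20 | 3/4 | 1/10 |
| (3,2) | −1/20 | 3/4 | 3/10 |
| (3,3) | −6/35 | 4/7 | 3/5 |
| (5,1) | 1/3 | 2/3 | 0 |
| (5,2) | 4/35 | 4/5 | 3/35 |
| (5,3) | −2/27 | 43/54 | 5/18 |
| (5,4) | −19/189 | 16/27 | 32/63 |
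| (5,5) | −31/297 | 221/594 | 145/198 |

If $\alpha_l\ge0$, then (8) is a convex combination of functions bounded by $1$ on the half-plane.

Suppose $\alpha_l<0$. The function (8) is bounded on the half-plane, so by the Phragmén–Lindelöf principle it suffices to consider $\zeta=i\eta$. Put
$$z=\theta^{i\eta},\qquad w=\frac{1-i\eta}{1+i\eta},\qquad\kappa=\tfrac12\log\tfrac1\theta<0.28 .$$
Then $|1-w|^2=4\eta^2/(1+\eta^2)$, and
$$\begin{aligned}
|1-z|^2&=4\sin^2\kappa\eta\le(1+\kappa^2)|1-w|^2,\\
|1-zw|^2&=\frac{4(\sin\kappa\eta+\eta\cos\kappa\eta)^2}{1+\eta^2}\le(1+\kappa)^2|1-w|^2 .
\end{aligned}$$
Since $\alpha_l+\beta_l+\gamma_l=1$,
$$|\tau_l(i\eta)|^2=1-\beta_l\gamma_l|1-w|^2+|\alpha_l|\beta_l|1-z|^2+|\alpha_l|\gamma_l|1-zw|^2 .$$
This is at most $1$ provided
$$|\alpha_l|\Big(\frac{1.08}{\gamma_l}+\frac{1.64}{\beta_l}\Big)\le1 .$$
In the six rows with $\alpha_l<0$, the left side is below $0.92$, $0.29$, $0.81$, $0.45$, $0.50$ and $0.62$ respectively. Conditions 1 and 2 are proved.

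## 5. Positivity

In each case $d>0$ on $(0,1)$. This is clear for $m=2$. For $m=3$ it follows from $25^2<4\cdot10\cdot16$. For $m=5$, with $\xi=1-2s$,
$$\frac{16\,d(s)}s=9+102\xi^2+312\xi^3+217\xi^4=9(1-\xi^2)^2+13\xi^2(3+4\xi)^2+3\xi^2.\tag{9}$$
Hence $H>0$ for $\theta<t\le1$.

For $t\ge1$, integrating (6) gives
$$H(s,t)=c\,d(s)+(t-1)\Big(a(s)+\frac{b(s)}t\Big)+\frac{\Psi(ts)-\Psi(s)}s,\qquad c=1-\frac{\theta\log(1/\theta)}{1-\theta}.\tag{10}$$
For $m=2,3,5$ respectively, $c=0.189\ldots>\frac16$, $c=0.233\ldots>\frac3{14}$ and $c=0.253\ldots>\frac14$. It remains to show that (10) is nonnegative.

### The case $m=2$

For $ts\le1$, (10) reads
$$\frac Hs=3c(1-s)+(t-1)\Big[10t-8+\frac1t-s\Big(5t^2+5t-\frac{17}2+\frac3{2t}\Big)\Big].$$
The right side is affine in $s$ and positive at $s=0$. At the other endpoint $s=1/t$, the bound $c>\frac16$ gives
$$H\Big(s,\frac1s\Big)\ge\frac{1-s}s\Big[\Big(5-13s+\frac{17}2s^2\Big)+\frac32s^2(1-s)\Big]\ge\frac32s(1-s)^2,$$
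because $13^2<170$. Thus $H\ge0$ for $ts\le1$.

For $ts>1$ we have $\partial_tH=6\chi^2+s\chi/t^2$. This is nonnegative unless $-\frac16<\chi<0$. In that case $s<\frac79$ and $\partial_tH\ge-s^2/(24t^4)$, so
$$H(s,t)\ge\frac32s(1-s)^2-\frac{s^5}{72}\ge s\Big(\frac2{27}-\frac1{72}\Big)>0 .$$

### The case $m=3$

For $ts>1$ we have $\partial_tH=a\ge0$, so we may assume $ts\le1$. Put $h=t-1$ and $v=h+\frac3{14}$. Then (10) gives $H/s\ge A_0-A_1s+A_2s^2$, where
$$A_0=10v+30h^2,\qquad A_1=25v+105h^2+35h^3,\qquad A_2=16v+84h^2+56h^3+14h^4 .$$
Expanding,
$$\frac{4A_0A_2-A_1^2}5=3v^2+\frac97h^2+7h^4(h-1)^2+h^3\,(84h^3-74h+27).$$
By the AM–GM inequality,
$$84h^3+\tfrac{27}2+\tfrac{27}2\ge3\cdot15309^{1/3}\,h\ge74h .$$
So the discriminant of the quadratic in $s$ is negative, and $H>0$.

### The case $m=5$

Terminating decimals in this subsection are exact. Define the polynomials
$$\begin{aligned}
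M(s)&=\tfrac14s\,d(s)-\Psi(s),\\
C(s)&=\Psi(s)+0.04+(0.55-s)\Psi'(s),\\
K(s)&=M(s)-0.04+(0.55-s)\big(a(s)+\tfrac12b(s)\big).
\end{aligned}$$
In the variable $\xi=1-2s$,
$$\begin{aligned}
16\Psi&=(1+\xi)(5\xi-30\xi^3+33\xi^5),\\
256M&=9-98\xi+31\xi^2+588\xi^3+175\xi^4-650\xi^5-311\xi^6,\\
256K&=8.76+12.4\xi+41.4\xi^2-444\xi^3-567\xi^4+1750\xi^5+1889\xi^6 .
\end{aligned}$$

The Bernstein coefficients $q_i$ of a polynomial $Q$ of degree $p$ on $[s_0,s_1]$ are defined by
$$Q\big(s_0+(s_1-s_0)v\big)=\sum_{i=0}^pq_i\binom piv^i(1-v)^{p-i}.$$
If they are all positive, then $Q>0$ on the interval. Those of $\Psi''$ on $[0,0.2]$ are $280$, $154$, $78.4$, $34.72$ and $10.816$, so $\Psi$ is convex there. The following table shows in the same way that each listed polynomial is positive on the stated interval.

| Polynomial | Interval in $s$ | $\lfloor10^4q_0\rfloor,\dots,\lfloor10^4q_6\rfloor$ |
|---|---|---|
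| $C$ | [0.2, 0.45] | 4097, 5674, 3540, 1643, 618, 211, 98 |
| $C$ | [0.45, 0.55] | 98, 53, 55, 83, 115, 135, 135 |
| $\Psi+0.04$ | [0.55, 0.6] | 135, 101, 73, 49, 32, 20, 14 |
| $\Psi+0.04$ | [0.6, 0.7] | 14, 3, 14, 48, 102, 169, 243 |
| $\Psi+0.017$ | [0.7, 0.95] | 13, 196, 419, 569, 491, 137, 37 |
| $\Psi+0.017$ | [0.95, 1] | 37, 17, 7, 12, 36, 86, 170 |
| $M-0.044$ | [0.2, 0.28] | 1356, 1190, 989, 772, 556, 352, 167 |
| $K$ | [0.28, 0.3] | 223, 194, 170, 151, 137, 127, 119 |
| $K$ | [0.3, 0.55] | 119, 31, 469, 490, 366, 304, 324 |
| $M-0.044$ | [0.55, 0.7] | 284, 455, 596, 682, 700, 650, 551 |
| $M-0.021$ | [0.7, 0.86] | 781, 676, 515, 319, 129, 6, 10 |
| $M-0.021$ | [0.86, 1] | 10, 13, 114, 353, 775, 1415, 2290 |

Positivity of $C$ says that $(\Psi(Z)+0.04)/(0.55-Z)$ increases on $[0.2,0.55)$. So for $s$ in this interval, the graph of $\Psi$ over $[s,0.55]$ lies above the segment from $(s,\Psi(s))$ to $(0.55,-0.04)$. The table also gives $\Psi\ge-0.04$ on $[0.55,\infty)$. Therefore
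$$\Psi(Z)\ge\min\{\Psi(s),-0.04\}\qquad(0.2\le s\le Z).\tag{11}$$

Now put $Z=ts$ and $J=(Z-s)\big(a(s)+b(s)/t\big)$. By (10),
$$sH\ge M(s)+\Psi(Z)+J.\tag{12}$$
Complete the square in $\chi$, and use $(t-1)/t^2\le\frac14$, $s(1-s)\le\frac14$ and $|s(9-10s)|\le\frac{81}{40}$. This gives
$$J\ge-\frac{t-1}{t^2}\cdot\frac{s^3(1-s)(9-10s)^2}{84}\ge-0.004 .\tag{13}$$
We distinguish five ranges of $s$.

**(a) $0<s\le0.2$.** Here $\chi\ge0.2$, so $b\le0$ and $a+b\ge0$. Hence $sH\ge F(Z)$, where
$$F(Z)=\Psi(Z)-\Psi(s)+(Z-s)\big(a(s)+b(s)\big).$$
We have $F(s)=0$ and $F'(s)=d(s)>0$. Convexity gives $F\ge0$ on $[s,0.2]$. Since $\Psi(0.2)=-0.091392<-0.04$, (11) gives $F(Z)\ge F(0.2)$ for $Z\ge0.2$.

**(b) $0.2\le s\le0.28$.** By (11), (12) and (13),
$$sH\ge\min\{\tfrac14s\,d(s)-0.004,\ M(s)-0.044\}.$$
The second entry is positive by the table. For the first, $\xi>0$ and (9) give $\frac14s\,d(s)\ge\frac9{64}s^2>0.004$.

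**(c) $0.28\le s<0.55$.** Here $\chi<0$, so $b\ge0$. If $Z\le0.55$, then $1/t\ge\frac12$ and $J\ge(Z-s)(a+\frac12b)$. Bounding $\Psi$ below by the segment above, we see that the right side of (12) dominates an affine function of $Z$. That function equals $\frac14s\,d(s)>0$ at $Z=s$ and $K(s)>0$ at $Z=0.55$. If $Z\ge0.55$, then $sH\ge K(s)>0$, because $J$ increases with $Z$ and $\Psi(Z)\ge-0.04$.

**(d) $0.55\le s\le0.7$.** Here $sH\ge M(s)-0.04-0.004>0$.

**(e) $0.7\le s<1$.** Here $sH\ge M(s)-0.017-0.004>0$.

Condition 3 therefore holds for $m=2,3,5$. Proposition 4 proves Theorem 2, and (1) gives Theorem 1. ∎

## 6. Proof of Theorem 3

There is a polynomial $P\ge0$ on $[0,1]$ of degree $m$ with $\int_0^1P=1$ and $P(0)=D_m$ (see [DGS]). Explicitly:

- for $m=2j$, take $Q=\sum_{l\le j}(2l+1)p_l$ and $P=Q^2/Q(0)$;
- for $m=2j+1$, restrict this sum to $l\equiv j\pmod 2$ and take $P=2(1-s)Q^2/Q(0)$.

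Let $f$ be a smooth, positive, $m$-balanced density. We claim that
$$\int\frac{|\nabla f|^2}f\ge D_m\|f-1\|_2^2 .\tag{14}$$

For $x\ne y$, let $R$ be the orthogonal reflection of $\mathbb R^3$ exchanging $x$ and $y$, and put
$$\Gamma(x,y)=\nabla f(x)\cdot R\nabla f(y).$$
This reflection kernel is borrowed from the calibration proof of the isoperimetric inequality [He]. We have
$$2\Gamma(x,y)\le f(y)\frac{|\nabla f(x)|^2}{f(x)}+f(x)\frac{|\nabla f(y)|^2}{f(y)} .$$
Since $f$ is $m$-balanced, $\int P(s(x,y))f(y)\,dy=1$ for every $x$. Therefore
$$\iint P\,\Gamma\le\int\frac{|\nabla f|^2}f .$$

To compute the left side, note that the average of $f(Ox)f(Oy)$ over $O\in SO(3)$ is $\rho(s(x,y))$, where $\rho=\sum_l\|f_l\|_2^2\,p_l$. Let $e_1,e_2$ be an orthonormal basis of the tangent plane at $x$. Differentiate this identity along $e_i$ at $x$ and along $Re_i$ at $y$, and sum over $i$. We have
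$$\sum_i(e_i\cdot y)(x\cdot Re_i)=4s(1-s),\qquad\sum_ie_i\cdot Re_i=2s .$$
So the rotational average of $\Gamma$ is $s(1-s)\rho''-s\rho'=s\big((1-s)\rho'\big)'$. Two integrations by parts give
$$\iint P\,\Gamma=P(0)\big(\rho(0)-1\big)+\int_0^1\big((1-s)(sP)'\big)'(\rho-1)\,ds .$$
The last integral vanishes, because $\rho-1$ is orthogonal to polynomials of degree at most $m$. Also $\rho(0)-1=\|f-1\|_2^2$. This proves (14).

The heat flow preserves the constraints, so (14) applies to each $f^\delta=e^{\delta\Delta}f$. The entropy dissipation identity gives
$$S(f)=\int_0^\infty\!\!\int\frac{|\nabla f^\delta|^2}{f^\delta}\,d\delta\ \ge\ D_m\sum_{l\ge1}\|f_l\|_2^2\int_0^\infty e^{-2\lambda_l\delta}\,d\delta=\frac{D_m}2E(f).$$
Smoothing extends this to densities of finite entropy. Theorem 3 now follows from (1). ∎
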